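\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[T1]{fontenc}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Aff}{\mathbb{A}}\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\G}{\mathcal{G}}\newcommand{\Val}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}\newcommand{\fU}{\mathfrak{U}}\newcommand{\fu}{\mathfrak{u}}
\newcommand{\an}{{\operatorname{an}}}
\DeclareMathOperator{\ini}{in}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}\DeclareMathOperator{\id}{id}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

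\title{Skeleta determine smooth projective Berkovich spaces up to homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be $\C_p$, or any complete algebraically closed valued field with value group $\Q$ and a countable dense subset. We prove that the Berkovich space of every smooth projective $K$-variety of dimension $d$ is homeomorphic to a space $W_d(\Sigma)$ built from a finite complex $\Sigma$ by a universal procedure, which generalizes the construction of the Wa\.zewski dendrite. The homeomorphism type is a birational invariant. If the variety has a strictly semistable model, then $\Sigma$ may be taken to be the dual complex. In particular, all $d$-dimensional varieties with good reduction, over all such fields, have homeomorphic Berkovich spaces. Resolution of singularities is not used.
\end{abstract}

\maketitle

\section{Introduction}

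Throughout, $K$ is an algebraically closed field, complete for a nonarchimedean absolute value, with value group isomorphic to $\Q$ and with a countable dense subset. Examples are $\C_p$ and the completed algebraic closures of $\F_p((t))$ and $\Q((t))$. A \defi{variety} is integral and of dimension $d\ge1$.

The homotopy type of the Berkovich space $V^\an$ of a projective variety is that of a finite complex, by Berkovich \cite{Ber99} when there is a polystable model and by Hrushovski and Loeser \cite{HL} in general. Much less is known about the space itself. Hrushovski, Loeser and Poonen \cite{HLP} embedded it in $\R^{2d+1}$, and identified it when $V$ is a smooth curve: it is then a finite graph with copies of the Wa\.zewski universal dendrite attached at a dense set of points. In dimension $2$ or more, to our knowledge, the homeomorphism type was unknown even for projective space over $\C_p$, as was the question of whether it depends on $p$.

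We give an answer in every dimension. Let $P$ be a finite simplicial complex of dimension at most $d$. Put $P_0=P$. Given $P_n$, choose a rational triangulation of it, let $B_n$ be the $(d-1)$-skeleton, and form $P_{n+1}$ by gluing $B_n\times[0,1]$ to $P_n$ along $B_n\times\{0\}$. Choose the triangulations so that every rational subpolyhedron of dimension less than $d$ of any $P_m$ lies in some $B_n$ with $n\ge m$. The inverse limit of the projections $P_{n+1}\to P_n$ is the \defi{universal $d$-dimensional expansion} $W_d(P)$. Up to homeomorphism it is independent of the choices (Corollary~\ref{C:W}). Write $W_d$ for $W_d(\text{point})$. Then $W_1$ is the Wa\.zewski dendrite, and for a connected graph $G$ the space $W_1(G)$ is the universal $G$-dendrite of \cite{HLP}.

\begin{theorem}\label{T:main}
Let $V$ be a smooth projective $K$-variety of dimension $d$.
\begin{enumerate}[\upshape (a)]
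\item There is a finite simplicial complex $\Sigma$ of dimension at most $d$ such that $V^\an$ is homeomorphic to $W_d(\Sigma)$.
\item If $V'$ is smooth, projective and birational to $V$, then $V'^{\,\an}$ is homeomorphic to $V^\an$.
\end{enumerate}
\end{theorem}

The complex $\Sigma$ is a skeleton of $V^\an$, constructed from the function field. When a good model is available, it can be read off from the special fiber.

\begin{theorem}\label{T:semistable}
If $V$ has a projective strictly semistable model with dual complex $\Delta$, then $V^\an$ is homeomorphic to $W_d(\Delta)$.
\end{theorem}

\begin{corollary}
If $V$ has a smooth projective model, then $V^\an$ is homeomorphic to $W_d$. In particular, the homeomorphism type of $(\PP^d_{\C_p})^\an$ does not depend on $p$.
\end{corollary}

Away from maximal degenerations we obtain a complete classification when $d\ge4$.

\begin{corollary}\label{C:simple}
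Let $V$ and $V'$ be as in Theorem~\ref{T:semistable}, of dimension $d$, over possibly different fields. If $V^\an$ and $V'^{\,\an}$ are homeomorphic, then the dual complexes are simple homotopy equivalent. The converse holds if $d\ge4$ and both dual complexes have dimension less than $d$.
\end{corollary}

\begin{remark}
Smoothness cannot be dropped from Theorem~\ref{T:main}, already for curves \cite{HLP}. A countable dense subset is needed for $V^\an$ to be metrizable. We do not treat fields that are not algebraically closed, or larger value groups.
\end{remark}

Here is the plan of the proof. A back-and-forth argument characterizes $W_d(P)$ as the inverse limit of any sequence of \emph{collapses} onto $P$ in which every subpolyhedron of dimension less than $d$ eventually acquires a flap. Flaps exist in Berkovich spaces by Bertini's theorem. Collapses are harder to find, because a deformation retraction need not be a collapse. We construct them on compact domains with \'etale coordinates, by moving one coordinate at a time. The constructions for different coordinate systems do not glue. Instead, we use them one after another to remove a neighborhood of a divisor from $V^\an$ without changing the homeomorphism type. What remains lies in a single chart.

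Several ingredients come from elsewhere. Inflation, iterated curve fibrations and the control of forward branching are ideas of \cite{HL}. The polyhedral structure of skeleta is due to Ducros \cite{Duc}. The continuity argument in Section~\ref{S:flaps} is modeled on \cite{GRW}. Our back-and-forth is in the tradition of Fra\"iss\'e constructions of compacta \cite{KuKw,CK}, and inverse limits of collapses are studied in \cite{GG}. The closest earlier result that we know besides \cite{HLP} is de Felipe's work \cite{deF} on local valuation spaces, which classifies the one-dimensional links of normal surface singularities.

Sections~\ref{S:tree} and~\ref{S:universal} contain the topology. Section~\ref{S:flaps} constructs flaps, and Sections~\ref{S:lifting} and~\ref{S:domains} construct collapses. Section~\ref{S:removing} removes the divisor, and Section~\ref{S:proofs} proves the results above.

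\section{Tree retractions}\label{S:tree}

Polyhedra are compact and rational, and piecewise linear (PL) maps are rational. The elementary theory of \cite{RS} is valid in this setting, and PL homeomorphic finite complexes are rationally so \cite{Bey}.

\begin{lemma}\label{L:PL}
Let $u\colon P\to Q$ be a continuous map of polyhedra. If $qu$ is PL for some PL map $q$ on $Q$ with finite fibers, then $u$ is PL.
\end{lemma}

\begin{proof}
Triangulate so that $q$ is simplicial and $qu$ maps each open simplex affinely into an open simplex. Over an open simplex, $q$ is a trivial covering with affine sheets. So $u$ is affine on each simplex.
\end{proof}

A \defi{tree retraction} is a PL retraction $p\colon P\to Q$ equipped with the following data.
\begin{itemize}
\item A PL \defi{height} $H\colon P\to[0,\infty)$, with $H^{-1}(0)=Q$, such that $(p,H)$ has finite fibers.
\item A continuous family of maps $p_t\colon P\to P$, for $t\ge0$, with $pp_t=p$, $Hp_t=\min(H,t)$ and $p_tp_{t'}=p_{\min(t,t')}$, such that $p_t$ is the identity on $\{H\le t\}$.
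\end{itemize}
The fibers of $p$ are contractible graphs, that is, trees. For a PL function $\beta\ge0$ on $Q$, the map $z\mapsto p_{\beta(pz)}(z)$ is again a tree retraction, onto $\{H\le\beta p\}$, by Lemma~\ref{L:PL}. We call it the \defi{truncation} of $p$ at $\beta$.

A \defi{flap} of $Q$ along a subpolyhedron $B$ is a PL embedding $e$ of $B\times[0,1]$ into a polyhedron containing $Q$, with $e(b,0)=b$ and $e(b,s)\notin Q$ for $s>0$. The projection $Q\cup e(B\times[0,1])\to Q$ is a tree retraction. An elementary collapse, which removes a convex cell $\tau$ through a free facet, is of this form: if $B$ is the union of the other facets, then $(\tau,B)\cong(B\times[0,1],B\times\{0\})$.

\begin{lemma}\label{L:collapse}
Let $c\colon P\to Q$ be a composite of tree retractions, with $\dim P\le d$. Let $\eta>0$.
\begin{enumerate}[\upshape (a)]
\item One can obtain $P$ from $Q$ by successively attaching flaps along subpolyhedra of dimension less than $d$, so that the composite of the projections is $\eta$-close to $c$.
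\item Let $e$ be a flap of $Q$ in $P$. For all small rational $t>0$, some composite of tree retractions $P\to Q\cup e(B\times[0,t])$ is $\eta$-close to $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Triangulate so that all the factors of $c$ are simplicial and $Q$ has small mesh. Consider one factor, and a simplex $\kappa$ of its target. The simplices mapping onto $\kappa$ are the vertices and edges of a tree rooted at $\kappa$, namely the fiber over the barycenter. Remove these trees leaf by leaf, in order of decreasing $\dim\kappa$. Doing this for each factor gives a simplicial collapse of $P$ onto $Q$ in which each simplex $\tau$ is removed through a facet $\sigma$ with $c(\sigma)=c(\tau)$. So as a point $z$ is moved by the successive projections, its image under $c$ stays in the smallest closed simplex containing $c(z)$. This proves (a).

(b) Arrange also that the flap is a subcomplex, with its second coordinate affine on simplices. The subcomplex $Q$ is full, since $c$ is a simplicial retraction. Let $\chi$ be affine on simplices, equal to $0$ on $Q$, to the second coordinate on the flap, and to $1$ at all other vertices. Let $t$ be less than every positive value of $\chi$ at a vertex.

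Follow the collapse of (a), but remove only $\tau\cap\{\chi\ge t\}$, through $\sigma\cap\{\chi\ge t\}$. This collapses $P$ onto $\{\chi\le t\}$. Next, for the simplices $\tau$ that meet $Q$ but lie neither in $Q$ nor in the flap, remove $\tau\cap\{\chi\le t\}$ through $\tau\cap\{\chi=t\}$, in order of decreasing dimension. What remains is $Q\cup e(B\times[0,t])$. The resulting retraction $c'$ has $cc'$ close to $c$, as in (a). Also $c'$ is close to $cc'$, because its image is close to $Q$.
\end{proof}

\section{Universal expansions}\label{S:universal}

An \defi{expansion} of dimension $d$ is an inverse sequence $P_0\leftarrow P_1\leftarrow\cdots$ of tree retractions between polyhedra of dimension at most $d$. Its limit $X$ is compact and metrizable and contains each $P_n$. The projections $r_n\colon X\to P_n$ converge uniformly to the identity. Call the expansion \defi{universal} if for every $n$ and every subpolyhedron $B\subseteq P_n$ of dimension less than $d$, some $P_m$ contains a flap of $P_n$ along $B$.

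\begin{theorem}\label{T:unique}
If two universal expansions of dimension $d$ have the same first term $P_0$, then there is a homeomorphism between their limits that is the identity on $P_0$.
\end{theorem}

\begin{proof}
Fix metrics on the limits $X$ and $X'$. We write $\approx$ between maps that can be made as uniformly close as we wish. A \defi{spine} of $X$ is a retraction $r=cr_m\colon X\to Q$, where $c\colon P_m\to Q$ is a composite of tree retractions. For a given spine, $m$ can be taken arbitrarily large.

Suppose given spines $r=cr_m\colon X\to Q$ and $r'\colon X'\to Q'$, and a PL homeomorphism $\alpha\colon Q\to Q'$. We claim that there are a spine $\tilde r'\colon X'\to\tilde Q'$ and a PL homeomorphism $\tilde\alpha\colon P_m\to\tilde Q'$ extending $\alpha$, such that
\[
\tilde r'\approx r'\qquad\text{and}\qquad\tilde\alpha\approx\alpha c.
\]
By Lemma~\ref{L:collapse}(a), it suffices to extend $\alpha$ over a single flap, attached along some $B$, and to repeat. By universality, $Q'$ has a flap $e$ along $\alpha(B)$ in some term of the second expansion. By Lemma~\ref{L:collapse}(b), for small $t$ there is a spine $X'\to Q'\cup e(\alpha(B)\times[0,t])$ close to $r'$. Extend $\alpha$ by $(b,s)\mapsto e(\alpha(b),ts)$. This proves the claim.

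Put $f=\alpha r$ and $g=\alpha^{-1}r'$. Similarly put $\tilde f=\tilde\alpha r_m$ and $\tilde g=\tilde\alpha^{-1}\tilde r'$. Then $\tilde f\approx f$. Moreover $\alpha c\tilde g\approx\tilde\alpha\tilde g=\tilde r'\approx r'$, so $r\tilde g=c\tilde g\approx g$. Hence the distance from $\tilde g$ to $g$ exceeds the distance from $r$ to $\id_X$ by as little as we wish.

Start with the identity of $P_0$, and apply the claim alternately on the two sides, with $m$ tending rapidly to infinity. We obtain PL homeomorphisms $\alpha_n\colon Q_n\to Q_n'$, each extending the previous one, such that both spines at stage $n$ are within $O(2^{-n})$ of the identity. By the previous paragraph, the associated maps $f_n$ and $g_n$ converge uniformly. Their limits agree with $\alpha_n$ on $Q_n$ and with $\alpha_n^{-1}$ on $Q_n'$. Since $\bigcup Q_n$ and $\bigcup Q_n'$ are dense, the limits are mutually inverse.
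\end{proof}

\begin{corollary}\label{C:W}
The space $W_d(P)$ is well defined, and is homeomorphic to the limit of any universal expansion of dimension $d$ starting at $P$. If $P$ collapses onto $Q$, then $W_d(P)\cong W_d(Q)$.
\end{corollary}

\begin{proof}
The sequence defining $W_d(P)$ is universal. It stays universal when a collapse is added at its beginning.
\end{proof}

We also need a relative version. A function on $P_0$ is regarded as a function on each $P_n$ and on $X$, through the projections.

\begin{proposition}\label{P:relative}
In Theorem~\ref{T:unique}, suppose that the two expansions, with their heights and families $p_t$, coincide over $\{\psi\le1\}$ for some PL function $\psi$ on $P_0$. Then the homeomorphism can be chosen to be the identity over $\{\psi\le0\}$.
\end{proposition}

\begin{proof}
For each $m$, choose a PL function $\beta_m\ge0$ of $\psi$ that vanishes for $\psi\ge1/(m+1)$ and exceeds the heights on $P_{m+1}$ and $P'_{m+1}$ for $\psi\le1/(m+2)$. Let $p_m^+$ be the truncation of $P_{m+1}\to P_m$ at $\beta_m$. Define a retraction $\bar r_n$ of $X$ by
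\[
\bar r_n=\begin{cases}
r_n&\text{where }\psi\ge\frac1{n+1},\\
p_m^+r_{m+1}&\text{where }\frac1{m+2}\le\psi\le\frac1{m+1},\text{ for }m\ge n,\\
\id&\text{where }\psi\le0.
\end{cases}
\]
It is continuous because $r_m\to\id$ uniformly. Its image $\bar P_n$ is compact, and is locally a polyhedron where $\psi>0$. We have $X=\varprojlim\bar P_n$. The map $\bar P_{n+1}\to\bar P_n$ is the tree retraction $p_n^+$ where $\psi\ge1/(n+2)$, and is the identity elsewhere. Flaps exist along all subpolyhedra of $\bar P_n\cap\{\psi>0\}$ of dimension less than $d$.

The same holds for $X'$, and $\bar P_0=\bar P_0'$. The proof of Theorem~\ref{T:unique} now applies without change, since each use of Lemma~\ref{L:collapse} takes place in a compact polyhedron in $\{\psi>0\}$. It gives a homeomorphism that is the identity on $\bar P_0$.
\end{proof}

\section{Flaps in spaces of valuations}\label{S:flaps}

Normalize the absolute value so that $\log|K^\times|=\Q$. Let $k$ be the residue field. Let $F$ be the function field of a $d$-dimensional variety $V$, and let $\Val(F)\subseteq V^\an$ be the space of absolute values on $F$ extending that of $K$.

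For a transcendence basis $t=(t_1,\dots,t_d)$, let $S(t)\subseteq\Val(F)$ be the set of points that are \defi{monomial in $t$}, meaning that they restrict to a Gauss norm on $K(t)$. The map $|t|\colon S(t)\to\R_{>0}^d$ is proper and open, with finite fibers. By \cite[Theorem~5.1]{Duc} and \cite[Main Theorem]{DHLY}, a finite union of sets $S(t)$ is embedded by finitely many functions $\log|g|$ as a finite union of rational convex cells, possibly unbounded, of dimension at most $d$. On it, $\log|g|$ is PL with finitely many pieces for every $g\in F^\times$. A \defi{polyhedron in $\Val(F)$} is a compact subpolyhedron of such a union.

\begin{proposition}\label{P:flap}
Let $P$ be a polyhedron in $\Val(F)$, and let $B\subseteq P$ be a subpolyhedron of dimension less than $d$. Given finitely many $g\in F^\times$, there is a flap $e$ of $P$ along $B$, in a polyhedron in $\Val(F)$, such that $|g|(e(b,s))=|g|(b)$ for each of them.
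\end{proposition}

\begin{proof}
Write $b(g)=-\log|g|(b)$. Let $\Omega$ be a complete algebraically closed extension of $K$ with value group $\R$.

\emph{Step 1: good families.}
A family $\G=(g_1,\dots,g_N)$ of nonzero generators of $F$ defines a closed subvariety $U=\Spec K[\G^{\pm1}]$ of $\Gm^N$. For $w\in\R^N$, let $U_w\subseteq U_\Omega^\an$ be the affinoid $\{-\log|g_i|=w_i\}$. It has a flat formal model whose special fiber is the initial degeneration $\ini_wU$, which is empty or of pure dimension $d$; see \cite{Gub,MS}. If $\ini_wU$ is reduced, it is the canonical reduction, and each of its generic points has a unique preimage, a Shilov point \cite[Proposition~2.4.4]{Ber90}. The Shilov points are then exactly the points of $U_w$ that are monomial in some $d$ of the $g_i$.

Call $\G$ \defi{good at $b$} if, for $w=b(\G)$, the scheme $\ini_wU$ is integral and the Shilov point maps to $b$. This depends only on the multiplicative group generated by $\G$. It persists when a nonzero $g\in K[\G^{\pm1}]$ is added to $\G$, because this replaces $\ini_wU$ by the open subset on which the normalized reduction of $g$ does not vanish.

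\emph{Step 2: some family is good at every point of $B$.}
Let $\fu$ be an ultrafilter on the Boolean algebra generated by the subpolyhedra of $B$. Sending $g$ to the germ along $\fu$ of $b\mapsto b(g)$ defines a valuation $v$ on $F$, possibly of higher rank. Some $S(t^0)\cap B$ belongs to $\fu$, so $v$ is monomial in $t^0$, and hence Abhyankar over $K$. By \cite[Theorem~3.4]{KK}, there is a transcendence basis $t$ in which $v$ is monomial and such that $F$ lies in the absolute inertia field of $K(t)$.

Choose $z\in F$ whose residue at $v$ is a nonzero generator of the residue extension, and whose value is positive at every other extension of $v|_{K(t)}$. The characteristic polynomial of $z$ over $K(t)$ reduces to $Z^m\mu(Z)$, with $\mu$ irreducible and $\mu(0)\ne0$. Since $\mu$ is a simple factor, $F=K(t,z)$. Clear denominators to obtain $\Psi\in K[t,Z]$, with leading coefficient $a(t)$.

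On some member of $\fu$, the following hold: $b(z)=0$; the initial forms of $\Psi$ and $a$ are the same as at $v$; and $b(a)$ is the least value of a term of $a$. We may also assume that $b\in S(t)$ there. Indeed, write an algebraic equation for each $t^0_i$ with coefficients in $K[t]$. On a member of $\fu$, the value of each coefficient is the least value of its terms. There the graded residues of $t^0$ are algebraic over those of $t$, so the latter are algebraically independent. At such $b$, the family $(t,z,a)$ is good: its initial degeneration is defined by $\mu=0$ in $\Spec k[t^{\pm1},Z^{\pm1},\ini(a)^{-1}]$.

By compactness of the space of ultrafilters, there are finitely many families $\G_\nu$, one of which is good at any given point of $B$. Fix a finitely generated $K$-algebra $A$ with fraction field $F$. Adding numerators and denominators as in Step~1, we first arrange that $A\subseteq K[\G_\nu^{\pm1}]$, and then that $\G_\nu$ is a set of algebra generators of $A$. Then any finite subset $\G$ of $A-\{0\}$ containing all the $\G_\nu$ is good on all of $B$. We include in $\G$ numerators and denominators of the given functions, and of functions embedding $P$. We identify $P$ with its image in $\R^N$.

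\emph{Step 3: a general Laurent polynomial.}
On each open cell $\sigma$ of the Gr\"obner complex \cite[\S2.5]{MS}, $\ini_wU$ is a fixed scheme $\ini_\sigma U$, defined over $k$ and invariant under the subtorus $T_\sigma$ parallel to $\sigma$. Choose rational affine functions $\ell_j$, with integer slopes, whose hyperplane arrangement refines this complex and has $B$ as a subcomplex. From now on $\sigma$ denotes an open cell of this arrangement. Put $\Lambda=N\sum_j\min(0,\ell_j)$, and write
\[
\Lambda(w)=\min_m\,(\gamma_m+\langle m,w\rangle),
\]
where $m$ runs over all lattice points of the Newton polytope and each $\gamma_m\in\Q$ is as small as possible. Thanks to the factor $N$, the differences of the $m$ attaining the minimum on $\sigma$ generate the lattice $\sigma^\perp\cap\Z^N$.

Let $f=\sum c_m\G^m$, where $-\log|c_m|=\gamma_m$ and the $c_m$ have general leading coefficients. For $\sigma\subseteq B$, the quotient $(\ini_\sigma U)/T_\sigma$ is an integral variety of dimension $d-\dim\sigma\ge1$. The initial form of $f$ cuts out a general hyperplane section of it, for an immersion into projective space. By Bertini's theorem \cite[Th\'eor\`eme~6.3]{Jou}, the divisor $H_\sigma=\{\ini_\sigma f=0\}$ in $\ini_\sigma U$ is nonempty and reduced, and it is irreducible if $\dim\sigma\le d-2$. If $\dim\sigma=d-1$, choose one of its components.

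\emph{Step 4: the flap.}
For $b\in\sigma$ and $s\in[0,1]$, consider the affinoid in $U_b$ defined by $-\log|f|=\Lambda(b)+s$. For $s=0$, its reduction is the complement of $H_\sigma$. For $s>0$, its reduction is $H_\sigma\times\Gm$, because $\ini_\sigma f$ is not a zero divisor. Let $\tilde e(b,s)$ be its unique Shilov point, or the one belonging to the chosen component. Then $\tilde e(b,0)$ maps to $b$.

All these points lie in the closed set of points of $(U-\{f=0\})_\Omega^\an$ that are monomial in some $d$ members of $\G\cup\{f\}$. Tropicalization is proper. So as $(b',s')\to(b,s)$, the points $\tilde e(b',s')$ stay in a compact set, and each of their cluster points is a Shilov point of the affinoid attached to $(b,s)$. This proves continuity at $(b,s)$, unless $s>0$ and $b$ lies in a cell $\sigma$ of dimension $d-1$. In that case $b'\in\sigma$ for $b'$ near $b$. Choose a Laurent polynomial whose terms all have the same value on $\sigma$, and whose initial form vanishes on all components of $H_\sigma$ but the chosen one. The chosen Shilov point is the only one at which this polynomial has the same value as its terms. That condition is closed, so $\tilde e$ is continuous there too.

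Let $e$ be the projection of $\tilde e$ to $\Val(F)$. It is PL by Lemma~\ref{L:PL}. The values of $\G$ and $f$ at $e(b,s)$ determine $b$ and $s$, so $e$ is injective. If $e(b,s)\in P$, then $e(b,s)=b$, since $\G$ embeds $P$, and hence $s=0$.
\end{proof}

\section{Lifting paths to finite covers}\label{S:lifting}

This section gives a form of the finiteness of forward branching of \cite{HL} that is uniform in the valuation on the ground field. We detect branching by torsion in the Jacobian, a device familiar from proofs of semistable reduction.

\begin{lemma}\label{L:curve}
Let $C$ be a smooth projective curve over an algebraically closed field $E$, and let $x\colon C\to\PP^1$ be finite. There is a finite set $\G_0\subseteq E(C)^\times$ with the following property. Let $\Omega$ be the completion of $E$ for any nontrivial nonarchimedean absolute value. If two distinct tangent directions at a point $\zeta\in C^\an_\Omega$ both map to the direction of $\infty$, then some $\log|g|$ with $g\in\G_0$ has nonzero slope in these directions.
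\end{lemma}

\begin{proof}
Consider the functions whose divisor is even away from the poles of $x$. Modulo squares they form a finite group, which is the same over $E$ and over $\Omega$. Let $\G_0$ be a set of representatives. It suffices to find such a function over $\Omega$ with odd slope in the two directions.

Continue the two directions to paths lifting the segment from $x(\zeta)$ to $\infty$. Their union contains a simple closed curve through $\zeta$, or else is an arc joining two poles $P$ and $P'$. Call this curve or arc $L$. Choose a skeleton $G$ containing a neighborhood of $\zeta$ in $L$, with $\zeta$ as a vertex, and let $\tau$ be the retraction onto $G$. On each edge of $L\cap G$, let $\theta$ rise with slope $1$ from both endpoints to the midpoint. Put $\theta=0$ elsewhere on $G$. Then $\divi\theta=\tau_*\mathcal{E}$ for a divisor $\mathcal{E}$ of the form $2D$ or $2D+P+P'$.

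Every principal divisor on $G$ is the retraction of a principal divisor \cite[Theorem~1.1]{BR}. So the class of $\mathcal{E}$ lies in the image of $\ker\tau_*$ in the Jacobian. This image is the group of points of a formal semiabelian scheme \cite{BR}, and so is divisible. After changing $D$ by an element of $\ker\tau_*$, we therefore have $\mathcal{E}=\divi g$. Then $\log|g|+\theta$ is harmonic on $G$, hence constant.
\end{proof}

Fix a transcendence basis $x_1,\dots,x_d$ of $F$. Put $F_i=K(x_1,\dots,x_i)$, and let $\pi_i$ denote restriction to the first $i$ coordinates. Let $\partial_i^{[n]}$ be the Hasse derivatives in $x_i$. For $w\in(\Aff^i)^\an$ and $s\ge0$, define the point $w^s$ by
\[
|g|(w^s)=\max_n|\partial_i^{[n]}g|(w)\,s^n.
\]
Thus $w^s$ moves toward $\infty$ in the line over $\pi_{i-1}(w)$. A \defi{level $i$ polynomial} is an element $f\in K[x_1,\dots,x_i]$ of positive degree in $x_i$. Where its leading coefficient is nonzero, put
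\[
D_f=\min_{n\ge1}\bigl(|f|/|\partial_i^{[n]}f|\bigr)^{1/n}.
\]
This is the distance from $x_i$ to the nearest root of $f$. For $s\le D_f(w)$, every factor of $f$ has the same absolute value at $w^s$ as at $w$.

Let $f_j$ be a level $j$ polynomial for each $j>i$. Let $N_i$ be the set of $y\in\Val(F)$ whose restriction to $F_i(f_{i+1},\dots,f_d)$ is a Gauss extension of $\pi_i(y)$. The map
\[
q_i=(\pi_i,|f_{i+1}|,\dots,|f_d|)\colon N_i\to\Val(F_i)\times\R_{>0}^{d-i}
\]
has finite fibers. Call a path in the target \defi{unbranched} if it has finitely many lifts that together exhaust the fiber at every time, and any two of which coincide from the moment that they meet. In that case, following these lifts up to a time $s$ defines a locally constant map from the preimage of the path up to time $s$ to the fiber at time $s$. So a connected subset of this preimage has at most one point in that fiber. In particular, lifts are determined by their initial points.

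\begin{proposition}\label{P:unbranched}
For every finite set $\G\subseteq F^\times$, there is a level $i$ polynomial $f$ with the following property. For all $w\in\Val(F_i)$ and $R\in\R_{>0}^{d-i}$, the path $s\mapsto(w^s,R)$, $0\le s\le D_f(w)$, is unbranched, and each $|g|$ with $g\in\G$ is constant along its lifts.
\end{proposition}

\begin{proof}
Let $E=F_{i-1}(f_{i+1},\dots,f_d)$, so that $F$ is finite over $E(x_i)$. The reduced ring of $F\otimes_E\overline E$ is the ring of rational functions on a finite disjoint union $C$ of smooth projective curves over $\overline E$. Take the elements of $\G$, together with the functions of Lemma~\ref{L:curve} for each component of $C$. Write their minimal equations over $E(x_i)$, with coefficients in $K[x_1,\dots,x_i][f_{i+1},\dots,f_d]$. Expand each coefficient in the variables $f_j$. Let $f$ be $x_i$ times the product of all the nonzero elements of $K[x_1,\dots,x_i]$ that appear.

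The pair $(\pi_{i-1}(w),R)$ defines a Gauss norm on $E$. Extend it to $\overline E$, and let $\Omega$ be the completion. Our path is a path toward $\infty$ in the line over $E$, and it lifts to such a path $I$ in the line over $\Omega$. The coefficients of the equations have constant absolute value along $I$. By Newton polygons, each of our functions takes only finitely many absolute values on the preimage of $I$ in $C_\Omega^\an$. So its absolute value is constant along each lift.

The map $C_\Omega^\an\to(\PP^1_\Omega)^\an$ is finite and open, so every point above $I$ lies on a lift of $I$. By Lemma~\ref{L:curve}, two lifts that meet cannot separate later. Thus $I$ is unbranched, and its lifts map onto the preimage of our path in $N_i$. Finally, two points above $I$ with the same image in $N_i$ are conjugate under an automorphism of $\Omega$ over $E$. This automorphism fixes their common image in $I$, and hence all later points of $I$. So the later parts of the two lifts are conjugate, and have the same image in $N_i$.
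\end{proof}

\section{Skeleta of domains with \'etale coordinates}\label{S:domains}

\subsection{Tame functions and inflation}

Let $V$ be smooth and projective. A \defi{domain} is a finite union of strictly affinoid domains in $V^\an$. A function on a domain is \defi{tame} if, on each member of a finite cover by domains, it has the form $q\log|g|$ with $q\in\Q$ and $g$ invertible. These are the usual model functions. Those defined on $V^\an$ are dense among continuous functions, and the domains are exactly the sets $\{\xi\ge0\}$ with $\xi$ tame. For $y\in\Val(F)$, the value at $y$ of a given tame function is determined by finitely many $|g|(y)$ with $g\in F^\times$. The same is therefore true of membership in a given domain. All fixed radii and thresholds below lie in $|K^\times|$.

A \defi{chart} is an affine open $U\subseteq V$ with an \'etale map $x\colon U\to\Aff^d$. Let $Y\subseteq U^\an$ be a domain, and put $Y^\circ=Y\cap\Val(F)$. Suppose that the Taylor series in $x_i$ of the functions on $U$ converge on $Y$ for the closed radius $\epsilon$. Then a disc of radius $\epsilon$ in the $x_i$-direction passes through each $y\in Y$, over the completed residue field of $y$. For $s\le\epsilon$, the \defi{inflation} $h^i_s(y)$ is the image of its Gauss point of radius $s$:
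\[
|g|(h^i_sy)=\max_n|\partial^{[n]}_ig|(y)\,s^n.
\]
We then say that $h^i$ is \defi{defined up to $\epsilon$}. It is continuous in $(y,s)$, and $h^i_sh^i_{s'}=h^i_{\max(s,s')}$. Sufficiently small translations of $\Aff^d$ lift to $Y$, and preserve any finitely many given tame functions and subdomains. The same holds for sufficiently small inflations.

\subsection{Admissible data}

\defi{Data} on $Y$ consist of radii $\epsilon_j>0$ and level $j$ polynomials $f_j$, for $1\le j\le d$, whose leading coefficients have no zero on $Y$. Put
\[
R_j=\max(\epsilon_j,D_{f_j}),\qquad\hat f_j(w)=|f_j|(w^{\epsilon_j}),\qquad T_j=\{w:w^{R_j(w)}=w\}.
\]
The functions $\log R_j$ and $\log\hat f_j$ are tame on $Y$. They are constant along $w^s$ for $s\le R_j(w)$. In each line, $T_j$ is the tree of closed discs of radius at least $\epsilon_j$ that contain a root of $f_j$. On $T_j$, the function $R_j$ is the radius, and $\hat f_j=|f_j|$. Define compact sets
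\[
M_i=\{y\in Y:\pi_j(y)\in T_j\text{ for all }j>i\}.
\]
The preimage of the Gauss points under a polynomial is the tree spanned by its roots and $\infty$. So the points of $M_i$ lying over $\Val(F_i)$ form the set
\[
M_i^\circ=M_i\cap Y^\circ=N_i\cap Y\cap\{D_{f_j}\ge\epsilon_j\text{ for all }j>i\}.
\]
In particular, the \defi{skeleton} $\Sigma=M_0$ is a polyhedron in $S(f_1,\dots,f_d)$, and $\hat f=(\hat f_1,\dots,\hat f_d)$ has finite fibers on it.

Call the data \defi{admissible} if the following hold for each $i$.
\begin{enumerate}[\upshape ({A}1)]
\item The inflation $h^i$ is defined up to $\epsilon_i$, maps $Y$ into itself, and preserves $R_j$ and $\hat f_j$ for $j>i$.
\item For each $y\in M_i^\circ$ with $q_i(y)=(w,R)$, the path $I_y\colon s\mapsto(w^s,R)$, $\epsilon_i\le s\le R_i(w)$, is unbranched for the restriction of $q_i$ to $M_i^\circ$.
\end{enumerate}
Inflations commute with one another, so (A1) implies that $h^i_s$ maps $M_i$ into itself. For $y\in M_i^\circ$ and $0\le s\le R_i(y)$, define the \defi{flow} $\gamma_i(y,s)$ as follows. For $s\le\epsilon_i$ it is $h^i_s(y)$, and afterward it follows the lift of $I_y$. It ends in $M_{i-1}^\circ$ and preserves $\hat f$. Lifts of constant paths are constant, so $\gamma_i(\gamma_i(y,s),s')=\gamma_i(y,\max(s,s'))$.

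\begin{lemma}\label{L:rho}
The flows are continuous. There is a continuous retraction $\rho\colon Y\to\Sigma$, given on $Y^\circ$ by running $\gamma_d,\dots,\gamma_1$ to the end. It is constant along every path in $Y^\circ$ on which $\hat f$ is constant.
\end{lemma}

\begin{proof}
Let $(y_n,s_n)\to(y,s)$ with $s_n\ge\epsilon_i$. The space $M_i$ is compact and metrizable. So along a subsequence, the arcs $\gamma_i(y_n,[\epsilon_i,s_n])$ converge in the Hausdorff metric, and their final points converge. The limit set is connected, lies over $I_y([\epsilon_i,s])$, and contains $h^i_{\epsilon_i}(y)$. By (A2), its only point over $I_y(s)$ is $\gamma_i(y,s)$. This proves continuity.

We obtain a continuous retraction $\rho^\circ\colon Y^\circ\to\Sigma$ preserving $\hat f$. It satisfies the last assertion, since $\hat f$ has finite fibers on $\Sigma$. For small $s>0$, the map $h_s=h^1_s\cdots h^d_s$ sends $Y$ into $Y^\circ$ and preserves $\hat f$. Hence $\rho=\rho^\circ h_s$ extends $\rho^\circ$.
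\end{proof}

Since $Y^\circ$ is dense in $Y$, a tame function preserved by the flows is preserved by $\rho$. Say that admissible data $(f'_j,\epsilon'_j)$ \defi{refine} $(f_j,\epsilon_j)$ if $f_j$ divides $f_j'$, $\epsilon_j'\le\epsilon_j$, and their flows preserve $\hat f$.

\begin{lemma}\label{L:refine}
For a refinement of admissible data, $\Sigma\subseteq\Sigma'$ and $\rho\rho'=\rho$. The map $\rho\colon\Sigma'\to\Sigma$ is a composite of $d$ tree retractions.
\end{lemma}

\begin{proof}
We have $T_j\subseteq T'_j$. The identity $\rho\rho'=\rho$ holds on $Y^\circ$ by Lemma~\ref{L:rho}, and hence on $Y$. Let
\[
\Sigma^{(i)}=\{y\in M_i:\pi_j(y)\in T'_j\text{ for all }j\le i\}.
\]
These are polyhedra, increasing from $\Sigma^{(0)}=\Sigma$ to $\Sigma^{(d)}=\Sigma'$. The flow $\gamma_i$ does not change $\pi_{i-1}$, and it moves $\pi_i$ toward $\infty$ inside $T_i'$. So it retracts $\Sigma^{(i)}$ onto $\Sigma^{(i-1)}$. The retraction preserves $(\hat f'_1,\dots,\hat f'_{i-1},\hat f_i,\dots,\hat f_d)$, which has finite fibers on $\Sigma^{(i-1)}$, so it is PL by Lemma~\ref{L:PL}. It is a tree retraction, with $H=\log(R_i/R_i')$ and $p_t(y)=\gamma_i(y,e^{-t}R_i(y))$.
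\end{proof}

\begin{lemma}\label{L:exist}
Let $\Xi$ be a finite set of tame functions on $Y$.
\begin{enumerate}[\upshape (a)]
\item There are admissible data whose flows preserve $\Xi$. They may be chosen to refine any given data.
\item Suppose that $h^d$ is defined up to $\epsilon$ and maps $Y$ into itself. Then there are admissible data with $\epsilon_d=\epsilon$ such that $\Xi$ is preserved by $\gamma_d$ from time $\epsilon$ on, and by all the other flows.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $\epsilon_i$ and $f_i$ for $i=d,\dots,1$ in turn. Take $\epsilon_i$ so small that (A1) holds and $h^i$ preserves $\Xi$; in (b), take $\epsilon_d=\epsilon$ instead. Apply Proposition~\ref{P:unbranched} to a set $\G$ that determines $\Xi$, membership in $Y$, and the conditions $D_{f_j}\ge\epsilon_j$ for $j>i$. We obtain a polynomial $f$, of degree $n$ in $x_i$ and with leading coefficient $a$. Paths are then unbranched in $M_i^\circ$, and preserve $\Xi$, up to time $D_f$.

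The difficulty is that $a$ may vanish on $Y$. Sufficiently small translations $c\in K^{i-1}$ preserve $M_i$, $\Xi$ and the $\hat f_j$ for $j>i$. So the same conclusions hold up to time $D_{f_c}$, where $f_c$ is the translate of $f$. Small balls are Zariski dense, so we can choose finitely many such $c$ for which the translates $a_c$ have no common zero. Then $\max_c|a_c|\ge\kappa>0$ on $Y$.

Let $\lambda\in K^\times$ be small, and put $\tilde f_c=f_c+\lambda x_i^{n+1}$. Over a point of $\pi_{i-1}(Y)$ where $|a_c|\ge\kappa$, the roots of $f_c$ are bounded by a constant $A$. At such a root, $|\tilde f_c|\le|\lambda|A^{n+1}$ and $|\partial_i^{[n]}\tilde f_c|\ge\kappa$. So for small enough $\lambda$, every root of $f_c$ is within $\epsilon_i$ of a root of $\tilde f_c$. Let $f_i=\prod_c\tilde f_c$, which has constant leading coefficient. At each point of $Y^\circ$ we have $R_i\le\max(\epsilon_i,D_{f_c})$ for some $c$. This gives (A2).

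To refine given data, add the logarithms of their functions $\hat f_j$ to $\Xi$, take the radii small, and multiply each $f_i$ by the given polynomial. This last step only shortens the paths.
\end{proof}

\begin{lemma}\label{L:contain}
Let $P\subseteq S(t)$ be a polyhedron in the interior of $Y$. Suppose that the $|t_j|$ are constant along the successive flows of all points of $Y^\circ$ near $P$. Then $P\subseteq\Sigma$.
\end{lemma}

\begin{proof}
Let $y\in S(t)$ be near $P$, with the $\log|t_j|(y)$ linearly independent modulo $\Q$. Only finitely many points of $\Val(F)$ have the same $|t_j|$ as $y$. So the flows fix $y$, and $y\in\Sigma$. Such points accumulate at every point of $P$, and $\Sigma$ is closed.
\end{proof}

The hypothesis can be ensured by preserving finitely many tame functions. Namely, write $t_j=g/g'$ with $g$ and $g'$ regular on $U$, and use $\log\max(|g|,c)$ and $\log\max(|g'|,c)$ for small $c$.

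\subsection{The homeomorphism type of a domain}

\begin{theorem}\label{T:domain}
If $\Sigma$ is the skeleton of admissible data on $Y$, then $Y\cong W_d(\Sigma)$.
\end{theorem}

\begin{proof}
Choose a domain $Y^+\subseteq U^\an$ containing $Y$ in its interior, on which the leading coefficients have no zero. Admissible data on $Y^+$ whose flows preserve a tame function defining $Y$ are also admissible on $Y$. Using Lemma~\ref{L:exist}(a) on $Y^+$, we construct successive refinements of the given data on $Y$, with skeleta $\Sigma=\Sigma_0\subseteq\Sigma_1\subseteq\cdots$ and retractions $\rho_n$. We meet two countable lists of requirements.

First, since $K$ has a countable dense subset, countably many tame functions separate the points of $Y$. We make $\rho_n$ preserve the first $n$ of them. By Lemma~\ref{L:refine} and compactness, $Y=\varprojlim\Sigma_n$, and the $\Sigma_n$ together with their intermediate polyhedra form an expansion.

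Second, let $B$ be a subpolyhedron of $\Sigma_m$ of dimension less than $d$. By Proposition~\ref{P:flap}, $\Sigma_m$ has a flap along $B$ that lies in $Y$. By Lemma~\ref{L:contain} on $Y^+$, we can make a later skeleton contain it. There are countably many pairs $(m,B)$, so we can treat them all. The expansion is then universal, and Corollary~\ref{C:W} applies.
\end{proof}

\begin{proposition}\label{P:compare}
Let $Y'\subseteq Y\subseteq U^\an$ be domains, and let $\psi$ be a tame function on $V^\an$ with $Y-Y'\subseteq\{\psi>1\}$. Suppose that $h^d$ is defined on $Y$ up to $\epsilon$, preserves $\psi$, and maps each of $Y$ and $Y'$ into itself. Suppose also that $h^d_\epsilon(Y)\subseteq Y'$. Then there is a homeomorphism $Y\to Y'$ that is the identity where $\psi\le0$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L:exist}(b), with $\Xi$ consisting of $\psi$ and a function defining $Y'$. The flows preserve $\psi$ and map $Y'$ into itself, and $\Sigma_0\subseteq M_{d-1}\subseteq Y'$. Carry out the construction of Theorem~\ref{T:domain} so that all later flows preserve $\Xi$, and all flaps preserve membership in $Y'$. Intersecting the resulting expansion with $Y'$ gives a universal expansion with limit $Y'$. The two expansions have the same first term, and they coincide over $\{\psi\le1\}$. Apply Proposition~\ref{P:relative}.
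\end{proof}

Away from a divisor, one set of polynomials serves for many domains at once.

\begin{proposition}\label{P:generic}
Let $U$ be a chart and $\G\subseteq F^\times$ a finite set. There are level $j$ polynomials $f_j$, with leading coefficients $a_j$, that have the following property. Put $\G'=\G\cup\{f_j,a_j:1\le j\le d\}$. Let $Y\subseteq U^\an$ be a domain on which no $f_j$ or $a_j$ vanishes. Suppose that $Y$ contains every path in $\Val(F)$ that meets it and along which all $|g|$ with $g\in\G'$ are constant. Then the $f_j$ are part of admissible data on $Y$, with skeleton $S(f_1,\dots,f_d)\cap Y$, whose flows preserve these $|g|$.
\end{proposition}

\begin{proof}
For $i=d,\dots,1$, let $f_i$ be given by Proposition~\ref{P:unbranched} for the set $\G\cup\{f_j,a_j:j>i\}$. The lifts at level $i$ also preserve $|f_j|$ and $|a_j|$ for $j\le i$. Given $Y$, choose $\epsilon_d,\dots,\epsilon_1$ in turn, so small that $\epsilon_i\le D_{f_i}$ on $Y$ and (A1) holds. Then $M_i^\circ=N_i\cap Y$ and $R_i=D_{f_i}$. So (A2) holds, and the flows are the lifts of Proposition~\ref{P:unbranched}.
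\end{proof}

\section{Removing a neighborhood of a divisor}\label{S:removing}

\begin{lemma}\label{L:push}
Let $\phi$ be a function on $V^\an$ such that $\{\phi\ge\delta\}$ is a domain. Let $\psi_1,\dots,\psi_m$ be tame functions with $\max_l\psi_l>1$ everywhere. Suppose that each $C_l=\{\psi_l\ge0\}$ lies in a chart whose inflation $h^d$ is defined on $C_l$ up to some $\epsilon_l$. Suppose that on $C_l$ this inflation preserves $\psi_1,\dots,\psi_m$, does not decrease $\phi$, and satisfies $\phi\circ h^d_{\epsilon_l}\ge\delta$. Then $V^\an\cong\{\phi\ge\delta\}$.
\end{lemma}

\begin{proof}
Let $Y_l=\{\phi\ge\delta\}\cup\{\psi_1\le1,\dots,\psi_l\le1\}$. Then $Y_0=V^\an$ and $Y_m=\{\phi\ge\delta\}$. Proposition~\ref{P:compare} gives a homeomorphism $Y_{l-1}\cap C_l\to Y_l\cap C_l$ that is the identity where $\psi_l=0$. Extend it by the identity to a homeomorphism $Y_{l-1}\to Y_l$.
\end{proof}

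\begin{proposition}\label{P:small}
Let $\omega$ be a nonzero section of a line bundle on $V$ equipped with a model metric. Then $V^\an\cong\{\|\omega\|\ge\delta\}$ for all small $\delta>0$.
\end{proposition}

\begin{proof}
Using general linear projections, cover $V$ by finitely many charts on which the bundle is trivial and the divisor of $\omega$ is quasi-finite over $\Aff^{d-1}$. Choose tame functions $\psi_l$ with $\max_l\psi_l>1$ such that each $C_l$ lies in one of these charts. On $C_l$ we have $\|\omega\|=|g|e^\xi$, with $g$ regular and $\xi$ tame. Take $\epsilon_l$ so small that the inflation preserves $\xi$ and all the functions $\psi$. Inflation does not decrease $|g|$. Since $g$ vanishes identically on no disc in the $x_d$-direction, $|g|\circ h^d_{\epsilon_l}$ is positive, and so is bounded away from $0$ on $C_l$. Apply Lemma~\ref{L:push}.
\end{proof}

With a semistable model we can remove much more. A \defi{strictly semistable model} of $V$ is a scheme over the valuation ring $K^\circ$, with generic fiber $V$, that is covered by affine opens $\U$ \'etale over schemes of the form
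\[
\Spec K^\circ[t_0,\dots,t_r,t_{r+1}^{\pm1},\dots,t_d^{\pm1}]/(t_0\cdots t_r-\varpi),\qquad0<|\varpi|<1.
\]
Assume that the model is projective, with an ample bundle $\mathcal L$. We take finitely many such $\U$, on which $\mathcal L$ is trivial, each of the form $\{u\ne0\}$ for a section $u$ of a power of $\mathcal L$. Let $\fU=\{\|u\|=1\}\subseteq V^\an$ be the set of points reducing into $\U$.

We recall the following from \cite[\S5]{Ber99}; see also \cite{GRW}. There is a retraction $\tau$ of $V^\an$ onto a polyhedron $S\subseteq\Val(F)$ that is PL isomorphic to the dual complex. For $y\in\fU$, the point $\tau(y)$ is monomial in $t=(t_1,\dots,t_d)$, with the same $|t_j|$ as $y$. So $\tau$ is constant on a connected subset of $\fU$ on which the $|t_j|$ are constant. Each $y$ is joined to $\tau(y)$ by a \defi{canonical path} in its fiber under $\tau$. This path stays in each $\fU$ containing $y$, and the absolute values of analytic functions on $\fU$ do not decrease along it.

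For a nonzero section $\omega$ of a power of $\mathcal L$, put $\phi(y)=\|\omega\|(y)/\|\omega\|(\tau y)$. Then $\phi\le1$.

\begin{proposition}\label{P:large}
We have $V^\an\cong\{\phi\ge\delta\}$ for every $\delta\in(0,1)$.
\end{proposition}

\begin{proof}
On $\U$, represent $\omega$ by a function $g$, and write its minimal equation $\sum a_n(t)g^n=0$ with $a_n\in K[t^{\pm1}]$. Choose a basis $x_1,\dots,x_d$ of the group of monomials in $t$ such that the terms of each $a_n$ have distinct degrees in $x_d$. By \'etaleness, an open disc of radius $|x_d(y)|$ in the $x_d$-direction passes through each $y\in\fU$, inside its residue class. For $s<1$, let $y_s$ be the inflation of $y$ by the radius $s|x_d(y)|$.

For a constant $M$ independent of $y$ and $s$, we have $|a_n|(y_s)\ge s^M|a_n|(\tau y)$. So along the canonical path from $y_s$ to $\tau y$, each $\log|a_n|$ with $a_n\ne0$ varies by at most $M|\log s|$. At every point of this path, two terms of the equation have equal absolute value. Hence $\log|g|$ stays within $M|\log s|$ of a set of bounded cardinality. By continuity, $\phi(y_s)\ge s^{M'}$ for another constant $M'$. Fix $s_1<s_2<s_3<1$ with $s_1^{M'}>\delta$ for all the $\U$.

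Cover $V^\an$ by finitely many sets $Z=\fU\cap\tau^{-1}(\kappa)$, where the subpolyhedron $\kappa\subseteq S$ is so small that $s_1|x_d|<\epsilon<s_2|x_d|$ on $Z$ for some constant $\epsilon$. Then $Z$ is the zero set of the nonpositive tame function
\[
\xi=\log\max(\|u\|,s_3)-\theta\circ\tau,
\]
where $\theta\ge0$ is a PL function on $S$ with zero set $\kappa$. For $y\in Z$, the disc of radius $\epsilon$ through $y$ has the following properties, the second by the Schwarz lemma.
\begin{enumerate}[\upshape (i)]
\item $\phi(h^d_\epsilon y)>\delta$.
\item For each $\fU'$ containing $y$, the disc lies in the generic fiber of $\U'$. On it, fixed generators of $\mathcal O(\U')$ differ from their values at $y$ by less than $s_3$, and each $t'_j/t'_j(y)$ differs from $1$ by less than $s_3$.
\end{enumerate}
The family of discs extends to a neighborhood of $Z$: truncate the Taylor series and apply Hensel's lemma. The inequalities above are strict, and the sets $\fU'$ are compact. So (i) and (ii) persist on $\{\xi\ge-\eta\}$ for some rational $\eta>0$.

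By (ii), each of these discs stays in $\fU'$, and on it $\tau$ and all the functions $\max(\|u'\|,s_3)$ are constant. So the inflation preserves every one of the functions $\xi$, and does not decrease $\phi$. Apply Lemma~\ref{L:push} to the functions $\psi=2+2\xi/\eta$.
\end{proof}

\section{Homeomorphism types of Berkovich spaces}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Choose a chart $U$ that is open in both $V$ and $V'$. Its complement in $V$ is the zero set of a section $\omega_0$ of a line bundle, which we equip with a model metric. Define $\omega_0'$ on $V'$ in the same way. Apply Proposition~\ref{P:generic} to a set $\G$ that determines $\|\omega_0\|$ and $\|\omega_0'\|$ on $\Val(F)$, and put $\Upsilon=S(f_1,\dots,f_d)$.

For large $n$, the section $\omega=\omega_0^n\prod_jf_ja_j$ is regular on $V$, and is nonzero exactly on $U\cap\{\prod_j f_ja_j\ne0\}$. Let $\lambda=-\log\|\omega\|$. The domains $\{\lambda\le R\}$ satisfy the hypotheses of Proposition~\ref{P:generic}. By Proposition~\ref{P:small} and Theorem~\ref{T:domain}, for large rational $R$ we have
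\[
V^\an\cong\{\lambda\le R\}\cong W_d(\Upsilon\cap\{\lambda\le R\}).
\]
This proves (a).

The same holds for $V'$, with a function $\lambda'$. On $\Upsilon$, both $\lambda$ and $\lambda'$ are PL, proper and bounded below. Subdivide $\Upsilon$ into finitely many pointed convex cells on which both are affine. Let $R$ exceed the values of $\lambda$ at the vertices, and let $R'$ exceed the maximum of $\lambda'$ on $\Upsilon\cap\{\lambda\le R\}$. For the unbounded cells $\sigma$, in order of decreasing dimension, remove the polytope $\sigma\cap\{\lambda\ge R,\ \lambda'\le R'\}$ through its facet $\lambda'=R'$. This collapses $\Upsilon\cap\{\lambda'\le R'\}$ onto $\Upsilon\cap\{\lambda\le R\}$. Now (b) follows from Corollary~\ref{C:W}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:semistable}]
Let $U$ be the generic fiber of one of the $\U$, and let $\omega_0$ be the corresponding section $u$. Choose $\G$ so that it determines $\|\omega_0\|$ and membership in each $\fU$, and contains the coordinates $t_j$ of every $\U$. Then $\tau$ is constant along any path on which all $|g|$ with $g\in\G$ are constant. Define $\Upsilon$ and $\omega$ as in the previous proof, and $\phi$ as in Section~\ref{S:removing}. By Propositions~\ref{P:large} and~\ref{P:generic} and Theorem~\ref{T:domain},
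\[
V^\an\cong W_d(\Upsilon\cap\{\phi\ge\delta\})\qquad\text{for every }\delta\in(0,1).
\]
For $\delta$ close to $1$, the polyhedron on the right is a regular neighborhood of $\Upsilon\cap\{\phi=1\}$, and so collapses onto it. It remains to prove that $\Upsilon\cap\{\phi=1\}=S$.

We have $\phi=1$ on $S$, and $S\subseteq\Upsilon$ by Lemma~\ref{L:contain}. Conversely, let $y\in\Upsilon$ satisfy $\phi(y)=1$. Let $g$ represent $\omega$ on some $\U$ with $y\in\fU$. Then $|g|$ is constant along the canonical path from $y$ to $\tau y$. For large $n$, both $g^nf_j$ and $g^n/f_j$ are analytic on $\fU$, so their absolute values do not decrease along this path. Hence each $|f_j|$ is constant along it. Lemma~\ref{L:rho}, applied on $\{\phi\ge\delta\}$, gives $y=\rho(y)=\rho(\tau y)=\tau y\in S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:simple}]
Let $\mathbf Q$ be the Hilbert cube, and let $(P_n)$ be the expansion defining $W_d(\Delta)$. The maps $P_{n+1}\times\mathbf Q\to P_n\times\mathbf Q$ are cell-like maps of compact Hilbert cube manifolds, and so are uniform limits of homeomorphisms \cite{Cha}. By Brown's theorem \cite{Bro}, $W_d(\Delta)\times\mathbf Q\cong\Delta\times\mathbf Q$. Chapman's classification \cite{Cha} says that $\Delta\times\mathbf Q\cong\Delta'\times\mathbf Q$ if and only if $\Delta$ and $\Delta'$ are simple homotopy equivalent. This gives the first assertion.

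By Wall's theorem \cite{Wall}, simple homotopy equivalent connected complexes of dimension at most $n$, where $n\ge3$, are related by expansions and collapses of dimension at most $n+1$. (See \cite[Chapter~I]{HMS} for the passage from cellular to PL moves.) Take $n=d-1$, and apply Corollary~\ref{C:W} and Theorem~\ref{T:semistable}.
\end{proof}

\begin{remark}
For maximal degenerations, the Berkovich space can remember the dual complex itself. Suppose that $\Delta$ is a closed $d$-manifold. Since $W_d(\Delta)$ has dimension $d$, the Mayer--Vietoris sequence shows that $\Delta$ is the smallest closed subset carrying the nonzero class in $\check H_d(W_d(\Delta);\Z/2\Z)$. So $V^\an$ determines $\Delta$ up to homeomorphism.
\end{remark}

\begin{remark}
By Corollary~\ref{C:W}, the space $W_d(P)$ depends only on the class of $P$ under expansions and collapses of dimension at most $d$. We do not know whether it determines this class in general.
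\end{remark}

\end{document}
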